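# The second plurigenus characterizes abelian varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal proper variety of maximal Albanese dimension over an algebraically closed field of characteristic $p>0$. We prove that if $h^0(X,2K_X)\le 1$, then the Albanese morphism of $X$ is birational. This is the optimal effective form of a theorem of Hacon, Patakfalvi and Zhang. There is no restriction on $p$, on the dimension, or on the Albanese variety.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic $p>0$. For a normal proper variety $X$, put $P_m(X)=h^0(X,mK_X)$. We say that $X$ has *maximal Albanese dimension* if its Albanese morphism $a:X\to A$ is generically finite onto its image.

### Known results

Over $\mathbb C$, Kawamata [Ka] characterized abelian varieties by the conditions $\kappa=0$ and $b_1=2\dim X$. Chen and Hacon [CH] proved Kollár's conjecture that a variety of maximal Albanese dimension with $P_2=1$ is birational to an abelian variety. In characteristic $p$, the best previous results I know are the following.

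* Hacon, Patakfalvi and Zhang [HPZ] proved that a smooth projective variety of maximal Albanese dimension with $\kappa(X)=0$ is birational to an abelian variety. They also characterized ordinary abelian varieties by $\kappa_S(X)=0$ and $b_1(X)=2\dim X$. Both hypotheses involve all the plurigenera.
* Baudin [Ba1, Theorem B] treated maximal Albanese dimension and $P_2=1$ when $A$ has **no supersingular factor**. He proved that $a$ is then surjective and generically purely inseparable, and birational if **also $P_p\le p-1$**.
* Baudin [Ba1, Theorem A] characterized ordinary abelian varieties by $S^0(X,\omega_X)\neq0$, $P_2=1$, $b_1=2\dim X$ and **separability of $a$**. In that setting he showed that separability follows from $P_4=1$ or from $P_p\le p-1$. He conjectured that $P_2=1$ suffices.
* For **surfaces**, the analogue of the Chen–Hacon theorem was proved by Baudin and Martin [BM], after work of Ferrari [Fe].

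### New results

**Theorem 1.** *Let $X$ be a normal proper variety of maximal Albanese dimension over $k$. If $P_2(X)\le1$, then the Albanese morphism of $X$ is birational.*

Varieties of maximal Albanese dimension have $P_1\geq1$ ([Ba2], reproved below). So if such a variety is not birational to an abelian variety, then $P_m\ge\lfloor m/2\rfloor+1$ for all $m$. In particular, the hypothesis $\kappa(X)=0$ of [HPZ] can be replaced by $P_m(X)=1$ for any single $m\ge2$.

Theorem 1 also proves Baudin's conjecture. Below, $S^0(X,\omega_X)$ is the stable image of the Cartier operator on $H^0(X,\omega_X)$.

**Corollary 2.** *A smooth projective variety $X$ over $k$ is birational to an ordinary abelian variety if and only if $S^0(X,\omega_X)\ne0$, $P_2(X)=1$ and $b_1(X)=2\dim X$.*

*Proof.* The conditions are necessary because they are birational invariants of smooth projective varieties. By [Ba1, Theorem D], the first two imply that $a$ is surjective and $A$ is ordinary. The third then makes $a$ generically finite, and Theorem 1 applies. ∎

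The proof of Theorem 1 does not use [Ba1], [Ba2] or [BM].

A standard example shows that $P_2$ cannot be replaced by $P_1$ in any characteristic. Take a genus $2$ curve $Y$ with an involution $\iota$ whose quotient is elliptic, and an elliptic curve $E$ with a point $t$ of order $2$. The surface $(Y\times E)/\langle(\iota,t)\rangle$ has maximal Albanese dimension, $P_1=1$ and $\kappa=1$.

We do not settle the separate question of [HPZ] of whether $\kappa=0$ and $b_1=2\dim X$ imply maximal Albanese dimension.

### Method

Section 3 uses arbitrary finite covers, in place of Frobenius, to obtain a form of generic vanishing. Combined with the multiplication on $\mathcal O_X$, this gives surjectivity of $a$ even when $A$ has supersingular factors.

The main new use of $P_2=1$ is Lemma 4.1. It says that a quadratic relation among canonical forms twisted by unipotent bundles can be checked on a single fibre of an isogeny. Subalgebras of the coordinate ring of that fibre therefore lift to algebras of rational functions. Lifting nilpotents excludes inseparability (Section 5). Lifting idempotents finishes the separable case (Section 6).

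## 2. Preliminaries

If $a:X\to A$ is the Albanese morphism of a normal proper variety, then $a^*:\hat A(k)\to\operatorname{Pic}X$ is injective. Moreover, $a$ does not lift through an isogeny of degree $>1$. It does not even lift rationally, because a rational lift is regular by normality. We write $\Delta+P$ for the twist of a divisor $\Delta$ by $a^*P$.

### Quoted results

Let $g=\dim A$ and let $\mathcal P$ be the Poincaré bundle on $A\times\hat A$. For $\mathcal F\in D^b(A)$ and a finite length sheaf $T$ on $\hat A$, put
$$\Phi(\mathcal F)=Rp_{2*}(p_1^*\mathcal F\otimes\mathcal P^{-1}),\qquad U_T=p_{1*}(\mathcal P^{-1}\otimes p_2^*T).$$

**(M)** (Mukai [Mu].) The functor $\Phi$ is an equivalence, and
$$\Phi(R\mathcal Hom(\mathcal F,\mathcal O))\cong(-1)^*R\mathcal Hom(\Phi\mathcal F,\mathcal O)[-g].$$
The functors $T\mapsto U_T$ and $T\mapsto\Phi^{-1}(T[-g])$ are exact equivalences from finite length sheaves supported at $0$ to unipotent bundles. If $H$ is ample on $\hat A$, then $p_{1*}(\mathcal P^{-1}\otimes p_2^*H)$ becomes a sum of anti-ample line bundles after pullback by an isogeny.

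**(B)** (Bhatt [Bh], extending Hochster and Huneke.) Let $M$ be a big and semiample line bundle on a proper variety $Y$ over $k$, and let $i<\dim Y$. Then $H^i(Y,M^{-1})$ is killed by pullback along some finite surjective morphism.

**(IS)** (Igusa, Serre [Se, Théorème 4].) For the Albanese morphism of a normal projective variety, $a^*:H^0(A,\Omega^1_A)\to\Omega^1_{k(X)/k}$ is injective.

**(T)** (Tanaka [Ta, Theorem 1.1], applied to the regular locus.) Let $Z$ be a normal variety over a field $F$ that is algebraically closed in the function field of $Z$. Let $\nu:Y\to Z$ be the map from the normalization of $(Z_{\overline F})_{\rm red}$. Then $\nu^*K_Z-K_Y$ is linearly equivalent to an effective divisor.

**(PR)** (Pink and Roessler [PR, Theorem 3.1], for the isogeny $[p^m]$.) Let $Z$ be an irreducible closed subvariety of an abelian variety over $k$. Suppose that $Z$ has finite stabilizer and $p^mZ=Z$ for some $m\ge1$. Then $Z$ lies in a translate of an abelian subvariety of $p$-rank $0$.

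### Isogenies

Let $\pi:B\to A$ be an isogeny with kernel $G$, and let $\hat G\subset\hat A$ be its Cartier dual. A $G$-module $V$ is the same as a module over $\mathcal O(\hat G)=\mathcal O(G)^\vee$. It decomposes as $V=\bigoplus_{\chi\in\hat G(k)}V_\chi$ according to support. This is the weight decomposition for the largest subgroup of $G$ of multiplicative type, so on a $G$-algebra it is a grading.

We have $(\pi_*\mathcal O_B)^\vee\cong U_{\mathcal O_{\hat G}}$, compatibly with the module structures and with enlarging $B$. This isomorphism fixes our sign conventions.

Put $X_B=X\times_AB$. For a Weil divisor $\Delta$ on $X$, put
$$H^0(X_B,\Delta)=H^0(X,\mathcal O_X(\Delta)\otimes a^*\pi_*\mathcal O_B).$$
Then
$$\text{the socle of }H^0(X_B,\Delta)_\chi\text{ is }H^0(X,\Delta+\chi).\tag{2.1}$$
An isogeny has trivial relative dualizing sheaf, so the dualizing sheaf of $X_B$ is the pullback of $\omega_X$.

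## 3. Generic vanishing up to finite covers

In this section $X$ is normal and projective of dimension $n$, and $a:X\to A$ is generically finite onto its image. A *cover* is the normalization of $X$ in a finite subextension of a fixed algebraic closure of $k(X)$. Covers form a directed system.

For a cover $Y$, with induced map $a_Y:Y\to A$, put
$$\mathcal E_Y=Ra_{Y*}\mathcal O_Y,\qquad \mathcal C_Y=\Phi(\mathcal E_Y),\qquad \Lambda_Y=\mathcal H^n(\mathcal C_Y).$$
The complex $\mathcal C_Y$ is the derived pushforward of a line bundle on $Y\times\hat A$, so it lies in degrees $[0,n]$. For $T$ of finite length, base change and Serre duality give
$$(\Lambda_Y\otimes T)^\vee=H^n(Y,a_Y^*U_T)^\vee=\operatorname{Hom}(U_T,a_{Y*}\omega_Y).\tag{3.1}$$

The first lemma combines Hacon's proof of generic vanishing [Ha] with (B).

**Lemma 3.1.** *For every cover $Y$ there is a cover $Y'\to Y$ such that $\tau_{<n}\mathcal C_Y\to\mathcal C_{Y'}$ is zero. Hence $\mathcal C_Y\to\mathcal C_{Y'}$ factors through $\Lambda_Y[-n]$.*

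*Proof.* Choose $H$ ample on $\hat A$ such that every $\mathcal H^i(\mathcal C_Y)\otimes H$ is globally generated and has no higher cohomology. Then
$$H^0(\mathcal H^i(\mathcal C_Y)\otimes H)=H^i(\hat A,\mathcal C_Y\otimes H)=H^i\big(Y,a_Y^*p_{1*}(\mathcal P^{-1}\otimes p_2^*H)\big).$$
By (M), on some cover of $Y$ the last bundle is a sum of inverses of big semiample line bundles. By (B), for $i<n$ these groups die on a further cover $Y_1$. By global generation, $\mathcal H^i(\mathcal C_Y)\to\mathcal H^i(\mathcal C_{Y_1})$ is zero for $i<n$.

Repeat this $n$ times. A composite of $n$ maps between complexes in degrees $[0,n-1]$, each zero on cohomology, is zero. ∎

The kernels of $\Lambda_X\to\Lambda_Y$ stabilize as $Y$ grows. Let $\bar\Lambda$ be the quotient of $\Lambda_X$ by the stable kernel, and put $S=\operatorname{Supp}\bar\Lambda$. By (3.1), $H^0(X,K_X+P)\neq0$ for all $P\in S(k)$.

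**Lemma 3.2.** *We have $0\in S$ and $pS\subset S$. In particular $P_1(X)\geq1$.*

*Proof.* Suppose that $\Lambda_X\to\Lambda_Y$ vanishes near $0$. Then near $0$ the map $\mathcal C_X\to\mathcal C_Y$ factors through $\tau_{<n}\mathcal C_Y$. By Lemma 3.1, $\mathcal C_X\to\mathcal C_{Y'}$ vanishes near $0$ for some cover $Y'$. Its derived fibre at $0$ is $R\Gamma(X,\mathcal O)\to R\Gamma(Y',\mathcal O)$, which is nonzero on $H^0$. This contradiction shows that $0\in S$.

Now suppose that $\Lambda_X\to\Lambda_Y$ vanishes near $pP$. The map $X^{1/p}\to A$ factors through the Frobenius isogeny $F:A^{1/p}\to A$. By flat base change, $\Lambda_{X^{1/p}}\to\Lambda_{Y^{1/p}}$ is the pullback, along the dual of $F$, of the analogous map formed over $A^{1/p}$.

Under the isomorphism of schemes $A^{1/p}\cong A$, that analogous map is $\Lambda_X\to\Lambda_Y$, and $F^*P$ is $P^{\otimes p}$. So $\Lambda_{X^{1/p}}\to\Lambda_{Y^{1/p}}$ vanishes near $P$. Hence $P\notin S$. ∎

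Call a map $U_T\to a_*\omega_X$ *stable* if the corresponding functional in (3.1) factors through $\bar\Lambda\otimes T$.

**Proposition 3.3.**

1. *If $S\cap(-S)$ is finite, then $a$ is surjective.*
2. *If $S\cap(-S)=\{0\}$, then there is a stable map $U_T\to a_*\omega_X$, with $T$ supported at $0$, that is surjective at the generic point of $A$.*

*Proof.* Choose a cover in whose $\Lambda$ the sheaf $\bar\Lambda$ embeds, and apply Lemma 3.1 to it. We get a cover $Y$ and a factorization of the pullback map
$$\mathcal E_X\to\mathcal Q\to\mathcal E_Y,\qquad\text{where }\Phi(\mathcal Q)=\bar\Lambda[-n].$$

By Lemma 3.2 and Krull's intersection theorem, $\Lambda_X\otimes T_0\to\Lambda_Y\otimes T_0$ is nonzero for $T_0=\mathcal O_{\hat A}/\mathfrak m_0^j$ with $j\gg0$. Put $U_0=U_{T_0}$. Choose a functional $\lambda$ on $H^n(A,\mathcal E_Y\otimes U_0)$ whose pullback to $H^n(A,\mathcal E_X\otimes U_0)$ is nonzero. That pullback corresponds to a nonzero map $s:a^*U_0\to\omega_X$.

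By Serre duality, $\lambda$ is a map $\mathcal E_Y\otimes U_0\to\mathcal O_A[g-n]$. The multiplication of $\mathcal E_Y$ gives a pairing
$$\mathcal Q\otimes^L\mathcal Q\otimes U_0\to\mathcal E_Y\otimes^L\mathcal E_Y\otimes U_0\to\mathcal E_Y\otimes U_0\to\mathcal O_A[g-n].$$
Write $\mathcal F^\dagger=R\mathcal Hom(\mathcal F,\mathcal O_A)[g-n]$, and let $\alpha:\mathcal Q\otimes U_0\to\mathcal Q^\dagger$ be the adjoint of this pairing.

By duality, $\mathcal E_X^\dagger=Ra_*\omega_X^\bullet[-n]$. This complex lies in degrees $\geq0$, and its $\mathcal H^0$ is $a_*\omega_X$. Since $\mathcal E_X\to\mathcal E_Y$ is multiplicative, the composite
$$\mathcal E_X\otimes U_0\to\mathcal Q\otimes U_0\xrightarrow{\ \alpha\ }\mathcal Q^\dagger\to\mathcal E_X^\dagger\tag{3.2}$$
induces $a_*s$ on $\mathcal H^0$. The map $a_*s$ is surjective at the generic point of $a(X)$. In particular $\alpha\ne0$.

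Since $U_0$ is unipotent, $\Phi(\mathcal Q\otimes U_0)=\Lambda_1[-n]$, where the sheaf $\Lambda_1$ is an iterated extension of copies of $\bar\Lambda$. By (M), $\Phi(\mathcal Q^\dagger)=R\mathcal Hom(\Lambda_2,\mathcal O)$, where $\Lambda_2=(-1)^*\bar\Lambda$. So $\Phi(\alpha)$ is a nonzero element of
$$\operatorname{Hom}(\Lambda_1\otimes^L\Lambda_2,\mathcal O[n])=H^{g-n}(\hat A,\Lambda_1\otimes^L\Lambda_2)^\vee.$$
The complex $\Lambda_1\otimes^L\Lambda_2$ lies in degrees $\le0$ and is supported on $S\cap(-S)$. If this set is finite, we must have $g=n$. This proves (1).

In case (2), $\Phi(\alpha)$ is a functional on $\Lambda_1\otimes\Lambda_2$. This tensor product does not change if we replace $\Lambda_1$ by $T_1=\Lambda_1/\operatorname{Ann}(\Lambda_2)\Lambda_1$, which has finite length and is supported at $0$. By functoriality in $\Lambda_1$, the map $\alpha$ factors through the unipotent bundle $\Phi^{-1}(T_1[-g])$. Write this bundle as $U_T$.

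By (3.2), the composite $U_T\to\mathcal Q^\dagger\to\mathcal E_X^\dagger$ gives a generically surjective map $U_T\to a_*\omega_X$. Its functional factors through $H^n(A,\mathcal Q\otimes U_T)=\bar\Lambda\otimes T$, so it is stable. ∎

Define
$$\Sigma=\{P\in\hat A(k): H^0(K_X+P)\ne0\text{ and }H^0(K_X-P)\ne0\}.$$
The finiteness of $\Sigma$ below is standard in characteristic $0$; see [CH] and [Pa].

**Corollary 3.4.** *Suppose that $a$ is the Albanese morphism and $P_2(X)\le1$. Then $P_1(X)=P_2(X)=1$, the set $\Sigma$ is finite, and $a$ is surjective.*

*Proof.* The first claim follows from Lemma 3.2. Let $|K_X|=\{D\}$. For $P\in\Sigma$ and $D_{\pm P}\in|K_X\pm P|$ we have
$$D_P+D_{-P}=2D.\tag{3.3}$$
This leaves finitely many possibilities for $D_P$, hence for $P$. Now apply Proposition 3.3(1). ∎

## 4. Three consequences of $P_2=1$

In Sections 4–6, $X$ is normal and projective of maximal Albanese dimension, with $P_1=P_2=1$. The Albanese morphism $a$ is surjective, so $n=g$. Put $L=k(X)$, let $s_0$ span $H^0(K_X)$, and let $D=\operatorname{div}s_0$.

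### Restriction to a fibre

Let $B\to A$ be an isogeny with kernel $G$. Dividing by $s_0^m$, identify $H^0(X_B,mK_X)$ with
$$N_m(B):=H^0(X_B,mD)\subset L\otimes_{k(A)}k(B).$$
Choose a closed point of $X_B$ that does not lie over $D$. Restriction to its $G$-orbit defines $G$-linear maps $\operatorname{res}:N_m(B)\to\mathcal O(G)$, compatible with products.

**Lemma 4.1.** *The map $\operatorname{res}$ is injective on the weight zero parts $N_1(B)_0$ and $N_2(B)_0$. If $E\subset\operatorname{res}(N_1(B)_0)$ is a subalgebra of $\mathcal O(G)$, then*
$$\operatorname{res}^{-1}:E\to N_1(B)_0\subset L\otimes_{k(A)}k(B)$$
*is a homomorphism of algebras.*

*Proof.* For $m=1,2$, the socle of $N_m(B)_0$ is $H^0(X,mD)=k$ by (2.1). The map $\operatorname{res}$ is injective on this socle, hence on $N_m(B)_0$.

Suppose that $f_1,f_2,f_3\in N_1(B)_0$ satisfy $\operatorname{res}f_1\cdot\operatorname{res}f_2=\operatorname{res}f_3$. Then $f_1f_2-f_3\in N_2(B)_0$ restricts to zero, so it is zero. ∎

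### Logarithmic forms

Let $\mathcal V$ be the space of $1$-forms with logarithmic poles along $D_{\rm red}$, on the open set where $X$ and $D_{\rm red}$ are smooth. It contains $a^*H^0(A,\Omega_A^1)$.

Every $P\in\hat A(k)$ has a connection $\nabla$, because it is a $p$-th power. If $\sigma$ is a nonzero rational section of $a^*P$ whose divisor is supported on $D$, then $\nabla\sigma/\sigma\in\mathcal V$. By (3.3), for $P\in\Sigma$ this applies to the section with divisor $D_P-D$.

**Lemma 4.2.** *If $\mathcal V$ spans $\Omega^1_{L/k}$ over $L$, then $\mathcal V=a^*H^0(A,\Omega^1_A)$. In particular $a$ is then separable.*

*Proof.* A wedge product of $g$ elements of $\mathcal V$ lies in $H^0(K_X+D)$, which is one-dimensional. Choose $\eta_1,\dots,\eta_g\in\mathcal V$ forming an $L$-basis of $\Omega^1_{L/k}$. By Cramer's rule, every element of $\mathcal V$ is a $k$-linear combination of the $\eta_i$. So $\dim_k\mathcal V=g$, and (IS) gives the claim. ∎

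### The Iitaka fibration

Let $L_D\subset L$ be the fraction field of $\mathcal O(X\setminus D)=\bigcup_mH^0(X,mD)$. It is algebraically closed in $L$, because $\mathcal O(X\setminus D)$ is integrally closed in $L$.

On a higher normal projective birational model we still have $P_1=P_2=1$, by Corollary 3.4, and the field $L_D$ can only shrink. Choose a higher model on which its transcendence degree is minimal. Then $L_D$ does not change on any further model. After a further blow-up and normalization we may therefore assume:

$(*)$ *There is a morphism $X\to W$ to a projective variety with $k(W)=L_D$.*

We assume $(*)$ until the end of Section 6.

**Lemma 4.3.** *There is an abelian subvariety $A'\subset A$ with the following properties, where $C=A/A'$ and $c:X\to C$ is the induced map.*

1. *$L_D$ is the algebraic closure of $k(C)$ in $L$.*
2. *There are $y\in L_D^*$, $m\ge1$ and an effective ample divisor $H$ on $C$ with $\operatorname{div}y+mD\ge c^*H$.*

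*Proof.* Let $\psi:X\to W'$ be any dominant morphism to a projective variety with $k(W')\subset L_D$. Let $H$ be an effective very ample divisor on $W'$, and let $(y_i)$ be a basis of $H^0(W',H)$. Clearing denominators, choose $y\in L_D^*$ and $m$ with all $yy_i\in H^0(mD)$. Since $|H|$ has no base points,
$$\operatorname{div}y+mD\ge\psi^*H.\tag{4.1}$$
So (1) implies (2).

Let $X_\eta$ be the generic fibre of $\psi:X\to W$. Suppose that $f\in L$ has poles on $X_\eta$ only along $D$. Its remaining poles on $X$ are bounded by some $\psi^*H$. By (4.1), $fy\in\mathcal O(X\setminus D)$, so $f\in L_D$. Thus $H^0(X_\eta,mD)=L_D$ for all $m\geq0$.

Let $Y$ be the normalization of the reduced geometric generic fibre. It is a variety over $\overline{L_D}$. A function on $Y$ with poles only over $D$ has a $p$-power that is defined on $X_\eta\otimes L_D^{\rm sep}$. By flat base change, such a function is constant. So (T) gives $P_2(Y)\le1$.

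The map $Y\to A_{\overline{L_D}}$ is generically finite onto its image. By Corollary 3.4, applied over $\overline{L_D}$, this image is a translate of an abelian subvariety. Abelian subvarieties are images of endomorphisms, so this one descends to some $A'\subset A$.

The map $c$ is constant on $Y$, so $k(C)\subset L_D$. Finally, $\dim C=g-\dim Y=\dim W$. This proves (1). ∎

## 5. The Albanese morphism is separable

**Proposition 5.1.** *The extension $L/k(A)$ is separable.*

### Set-up

Let $L_s$ be the separable closure of $k(A)$ in $L$. Take a power $q$ of $p$ so large that $L\subset L':=L_s^{1/q}$. Let $B=A^{1/q}\to A$ be the Frobenius isogeny, with infinitesimal kernel $G$. Then $L'=L_s\otimes_{k(A)}k(B)$, so $\operatorname{Spec}L'$ is a $G$-torsor over $\operatorname{Spec}L_s$. The subfield $L$ need not be $G$-stable.

Put $\Gamma=\hat G(k)$ and $\Gamma_C=\Gamma\cap\hat C$. The field $L'$ is graded by $\Gamma$, with projections $\operatorname{pr}_\chi$. We call this the grading by *weight*. It induces a coarser grading $L'=\bigoplus_\psi L'^{\,\psi}$ by $\Gamma/\Gamma_C$, which we call the grading by *degree*. We claim:
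$$\text{if }w\in L'\text{ is algebraic over }k(C),\text{ then }w\text{ has degree }0.\tag{5.1}$$
Indeed, $L_s/k(C)$ is separable, so $w^q$ is separable algebraic over $k(C)$. Hence $w\in k(C)^{1/q}(w^q)\subset L_s\cdot k(C)^{1/q}$. The weights of $k(C)^{1/q}$ lie in $\hat C$, which proves (5.1).

Fix invariant volume forms on $A$ and $B$. Duality and $\operatorname{Tr}_{L_s/k(A)}$ identify the generic stalk of $\omega_X$ with $\operatorname{Hom}_{L_s}(L,L_s)$. So the generic stalk of $\omega_{X_B}$ is $\operatorname{Hom}_{L_s}(L,L')$, with $G$ acting on the target. Let $\varepsilon$ be the element given by the inclusion $L\subset L'$. For a Weil divisor $\Delta$ on $X$ and $w\in L'^*$, we claim:
$$\operatorname{div}(w^q)+q\Delta\ge0\quad\Longrightarrow\quad w\varepsilon\in H^0(X_B,K_X+\Delta).\tag{5.2}$$

To see this, let $X'$ be the normalization of $X$ in $L'$. It has a finite map to $X_B$, and $X'\to B$ is separable. Over the smooth locus of $X$, the form $w\cdot\mathrm{vol}_B$ is a section of $\omega_{X'}$ twisted by the pullback of $\Delta$. Its trace to $X_B$ is the functional
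$$u\otimes b\longmapsto\operatorname{Tr}_{L'/k(B)}(wub)$$
on $L\otimes_{k(A)}k(B)$, which is $w\varepsilon$. The section extends over all of $X$ by reflexivity. This proves (5.2).

In particular $\varepsilon\in H^0(X_B,K_X)$. Its weight components are $\varepsilon_\chi=\operatorname{pr}_\chi|_L$. By (2.1),
$$\operatorname{pr}_\chi(L)\neq0\quad\Longrightarrow\quad H^0(K_X+\chi)\ne0.\tag{5.3}$$

### Step 1: $\Sigma\cap\hat C$ contains no nonzero torsion point

This assertion does not involve $q$, so we may enlarge $q$ while proving it.

Let $\chi\in\Sigma\cap\hat C$ have order $\ell$. Write $D_\chi-D=\Delta_+-\Delta_-$, with $\Delta_\pm$ effective and without common components. By (3.3), $\Delta_++\Delta_-\le D$. Put $D'=D-\Delta_-\geq0$.

Choose $z\in L^*$ with $\operatorname{div}z=\ell(\Delta_--\Delta_+)$. Then $z\in L_D$, and
$$\operatorname{div}z+2\ell D'=\ell D+\ell(D-\Delta_+-\Delta_-)\ge\ell D.$$
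Take $y,m,H$ as in Lemma 4.3 and put $y_1=y^\ell z^m\in L_D$. For a power $q_0\geq2m\ell$ of $p$, we get
$$\operatorname{div}y_1+q_0D'\ge c^*H.$$
Enlarge $q$ so that $L^{1/q_0}\subset L'$.

Let $P=\mathcal O_C(Z)\in\hat C(k)$. Ample line bundles on abelian varieties have sections, so there is $y_P\in k(C)^*$ with $\operatorname{div}y_P+H+q_0Z\ge0$. Put $w=(y_1y_P)^{1/q_0}$. By (5.2),
$$w\varepsilon\in H^0(X_B,K_X+D'+c^*Z).$$
The value of $w\varepsilon$ at $1$ is $w$, which has degree $0$ by (5.1). So $w\varepsilon$ has a nonzero component of some weight $\chi'\in\Gamma_C$. Hence $H^0(K_X+D'+P+\chi')\ne0$.

Thus finitely many translates of the closed set $\{P\in\hat C:H^0(K_X+D'+P)\ne0\}$ cover $\hat C$. Since $\hat C$ is irreducible, this set is all of $\hat C$.

By semicontinuity from $P=0$, for general $P\in\hat C$ the system $|2K_X+P|$ consists of a single divisor $M_P$. If $Z_P\in|K_X+D'+P|$, then $M_P=Z_P+\Delta_-$ and $M_{P+\chi}=Z_P+\Delta_+$. So
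$$M_{P+\chi}-M_P=\Delta_+-\Delta_-$$
for general $P$. Summing over $P,P+\chi,\dots,P+(\ell-1)\chi$ gives $\Delta_+=\Delta_-$. Therefore $\chi=0$.

### Step 2: $L$ is graded by degree

Let $e=\varepsilon/s_0\in N_1(B)\subset L\otimes_{L_s}L'\subset L'\otimes_{L_s}L'$. The torsor property gives an isomorphism
$$\Psi:L'\otimes_{L_s}L'\to\operatorname{Hom}_k(\mathcal O(\hat G),L'),\qquad u\otimes v\mapsto(r\mapsto u\cdot rv).$$
It takes total degree on the left to the degree of the values on the right.

The value $\Psi(e)(r)$ is the pullback to $X'$ of $re\in N_1(B)$, so it has poles only over $D$. Its $q$-th power therefore lies in $L_D$. By Lemma 4.3 and (5.1), $\Psi(e)(r)$ has degree $0$. Hence $e$ has total degree $0$.

It follows that the smallest $L_s$-subspace $V\subset L'$ with $e\in V\otimes L'$ is graded by degree. If $e=\sum u_i\otimes v_i$ with $u_i\in L$, then $\varepsilon(u)=\sum s_0(u_iu)v_i$. Since $\varepsilon$ is injective, the $u_i$ span $L$. So $V=L$, and $L=\bigoplus_\psi L^\psi$.

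### Step 3: $L^0=L_s$

Let $u,v\in L^0$. By (5.3) and Step 1,
$$\operatorname{pr}_0(uv)=\sum_{\chi\in\Gamma_C}\operatorname{pr}_\chi(u)\operatorname{pr}_{-\chi}(v)=\operatorname{pr}_0(u)\operatorname{pr}_0(v).$$
So $\operatorname{pr}_0:L^0\to L'$ is a homomorphism of $L_s$-algebras. As $L^0/L_s$ is purely inseparable, it is the inclusion. Thus $L^0$ has weight $0$.

Put $R=\mathcal O_{\hat G,0}$, so that $\mathcal O(G)_0=R^\vee$. Let $I\subset R$ be the annihilator of $L^0$, and let $I^\perp\subset R^\vee$ be its orthogonal. We need two facts.

*(i) $I^\perp\subset\operatorname{res}(N_1(B)_0)$.* Every submodule of $R^\vee$ is the orthogonal of its annihilator. By Lemma 4.1, $\operatorname{res}(N_1(B)_0)$ has the same annihilator as $N_1(B)_0$. This annihilator kills $\varepsilon_0$, which restricts to the inclusion on $L^0$. So it is contained in $I$, and (i) follows.

*(ii) $I^\perp$ is a sum of subalgebras of $\mathcal O(G)$.* Choose an affine variety $\operatorname{Spec}O_s$ over $A$ with function field $L_s$. Its pullback to $B$ is an affine variety $\operatorname{Spec}O'$ with function field $L'$. The algebra $O'\cap L^0$ spans $L^0$ over $L_s$. For a closed point $x$ of $\operatorname{Spec}O'$, let $E_x\subset\mathcal O(G)_0$ be the image of $O'\cap L^0$ under restriction to the orbit of $x$. An element $r\in R$ is orthogonal to every $E_x$ exactly when $(ru)(x)=0$ for all $x$ and all $u\in O'\cap L^0$. Since $O'$ is reduced, this means $r\in I$. So $I^\perp=\sum_xE_x$.

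As $G$ is infinitesimal, each element of $E_x$ is a constant plus a nilpotent. By (i), (ii) and Lemma 4.1, the same is true of every element of the submodule $N'=\operatorname{res}^{-1}(I^\perp)\subset N_1(B)_0$.

Suppose that $L^0\neq L_s$. Then $G$ does not fix $L^0$, so $I$ is not the maximal ideal and $\dim N'\ge2$. Choose a two-dimensional submodule $\langle1,f\rangle\subset N'$ with $f$ nilpotent. The action has the form $t\cdot f=f+\zeta(t)$ for a homomorphism $\zeta:G\to\mathbb G_a$. We have $\zeta\neq0$, because the socle of $N'$ is $k$.

The image of $\zeta$ is $\alpha_{p^j}$ for some $j\ge1$. The function $f^{p^j}$ is $G$-invariant, so it lies in $L$. It is also nilpotent, so it is zero. Thus $f$ is an equivariant map
$$\operatorname{Spec}(L\otimes_{k(A)}k(B))\to\alpha_{p^j}.$$
It trivializes the torsor $B/\ker\zeta\to A$ over $\operatorname{Spec}L$. So $a$ lifts rationally through an isogeny of degree $p^j>1$, which is impossible. Hence $L^0=L_s$.

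### Step 4: conclusion

By Step 3, every nonzero $L^\psi$ is one-dimensional over $L_s$. Take $0\neq u\in L^\psi$. Then $u^{-1}\in L^{-\psi}$, and
$$1=\sum_\chi\operatorname{pr}_\chi(u)\operatorname{pr}_{-\chi}(u^{-1}).$$
By (5.3), there is $\chi\in\Sigma$ of class $\psi$ with $\varepsilon_\chi\ne0$.

Let $s_\chi$ be a nonzero element of the socle of $\mathcal O(\hat G)\varepsilon_\chi$. It is a section of $K_X+\chi$. As a map $L\to L'$ it has the form $b\,\delta$. Here $b\in k(B)$ is a $G$-eigenfunction, that is, a rational section of $\chi$ on $A$. The functional $\delta:L\to L_s$ is nonzero and vanishes on $L^{\psi'}$ for all $\psi'\neq\psi$.

In the same way $s_0$ spans the socle of $\mathcal O(\hat G)\varepsilon_0$, so $s_0:L\to L_s$ vanishes on $L^{\psi'}$ for all $\psi'\ne0$. It follows that $\delta=v_\psi s_0$ for some nonzero $v_\psi\in L^{-\psi}$.

The rational section $s_\chi/s_0=v_\psi\cdot a^*b$ of $a^*\chi$ has divisor supported on $D$. Therefore
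$$d\log v_\psi+a^*(\nabla b/b)\in\mathcal V.$$
The $v_\psi$ span $L$ over $L_s$, so the forms $d\log v_\psi$ span $\Omega^1_{L/k(A)}$. Hence $\mathcal V$ spans $\Omega^1_{L/k}$. Lemma 4.2 now proves Proposition 5.1. ∎

## 6. The separable case

**Proposition 6.1.** *The morphism $a$ is birational.*

By Proposition 5.1 we may take $s_0=a^*\mathrm{vol}_A$. By Lemma 4.2, $\mathcal V=a^*H^0(A,\Omega_A^1)$.

### Step 1: $\Sigma=\{0\}$

Let $P\in\hat A(k)$, and let $\sigma$ be a nonzero rational section of $a^*P$ with divisor supported on $D$. Since $\nabla\sigma/\sigma\in\mathcal V$, we can change $\nabla$ by an invariant form so that $\nabla\sigma=0$. As $a$ is generically étale, $\nabla$ is then flat with zero $p$-curvature.

By Cartier descent, $P=P_1^{\otimes p}$ and $\sigma=\sigma_1^p$ for a rational section $\sigma_1$ of $a^*P_1$. We have $P_1\in\hat A(k)$, because the Néron–Severi group of $A$ is torsion-free. Repeating the argument shows that $\operatorname{div}\sigma$ is infinitely $p$-divisible, hence zero. So $P=0$.

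Thus $\Sigma=\{0\}$, and $S\cap(-S)=\{0\}$.

### Step 2: the module of stable forms

Let $B_j\to A$ be multiplication by $p^j$ on $A$, and put
$$F_\infty=\bigcup_jk(B_j),\qquad L_\infty=L\otimes_{k(A)}F_\infty.$$
The field $F_\infty$ is perfect. Let $F_{\rm et}$ be its maximal separable subextension over $k(A)$.

As in [HPZ], $X_B$ is connected for every étale isogeny $B\to A$. Otherwise $a$ would lift to the quotient of $B$ by the stabilizer of a component. So $L_{\rm et}=L\otimes_{k(A)}F_{\rm et}$ is a field. Since $L/k(A)$ is separable, $L_\infty$ is a perfect field, purely inseparable over $L_{\rm et}$.

The ring
$$\mathcal R=\varprojlim_j\mathcal O(\hat A[p^j])=\prod_{\chi\in\hat A[p^\infty](k)}\widehat{\mathcal O}_{\hat A,\chi}$$
acts $L$-linearly on $L_\infty$. For a coherent sheaf $\Lambda$ on $\hat A$, put
$$\Lambda^*=\varinjlim_j(\Lambda\otimes\mathcal O_{\hat A[p^j]})^\vee.$$
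This is the sum of the Matlis duals of the stalks $\Lambda_\chi$, so $\Lambda\mapsto\Lambda^*$ is exact. By (3.1), $\Lambda_Y^*=\varinjlim_jH^0(Y_{B_j},K_Y)$ for every cover $Y$. Define
$$N=\bar\Lambda^*\ \subset\ \Lambda_X^*=\bigcup_jN_1(B_j)\ \subset\ L_\infty.$$
By exactness, $N$ is the image of the trace $\Lambda_Y^*\to\Lambda_X^*$ for every sufficiently large cover $Y$. Its weight zero part $N_0$ is nonzero by Lemma 3.2, and has socle $k$. We claim:
$$N_0\text{ spans }L_\infty\text{ over }F_\infty.\tag{6.1}$$

The sheaf $T$ in Proposition 3.3(2) is a quotient of a sum of copies of the local ring of $\hat A[p^j]$ at $0$, for some $j$. So there are elements $f_i\in N_0\cap N_1(B_j)$ which, viewed as maps $(\pi_*\mathcal O_{B_j})^\vee\to a_*\omega_X$, are jointly surjective at the generic point.

The $k(B_j)$-span of $\sum_i\mathcal Rf_i$ is stable under $A[p^j]$. By descent it equals $V\otimes k(B_j)$ for a $k(A)$-subspace $V\subset L$. This $V$ contains the generic images of the $f_i$, so $V=L$. This proves (6.1).

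### Step 3: $N=\mathcal R\cdot N^{1/q}$ for every power $q$ of $p$

Here $N^{1/q}=\{f^{1/q}:f\in N\}$. Fix a cover $Y$ such that $N$ is the trace image from $Y$. Then $N$ is also the trace image from $Y^{1/q}$.

Let $B=B_j^{1/q}$, and put $G=\ker(B\to A)$ and $G_1=\ker(B\to A^{1/q})$. These isogenies $B\to A$ are cofinal with the $B_j\to A$. Put
$$Z_Y=Y^{1/q}\times_{A^{1/q}}B,\qquad Z_X=X^{1/q}\times_{A^{1/q}}B.$$

We have $Y^{1/q}\times_AB=G\times^{G_1}Z_Y$. Induction is exact for finite group schemes, so a Čech computation over $Y^{1/q}$ gives
$$H^n(Y^{1/q}\times_AB,\mathcal O)=\operatorname{Ind}_{G_1}^GH^n(Z_Y,\mathcal O).$$
Restriction to $Z_Y$ is evaluation at the identity, and its kernel contains no nonzero $G$-submodule. Dually, the image of $H^0(\omega_{Z_Y})$ generates $H^0(\omega_{Y^{1/q}\times_AB})$ as a $G$-module.

We compute the trace of $H^0(\omega_{Z_Y})$ along $Z_Y\to Z_X\to X_B$. The first map is the Frobenius twist of $Y_{B_j}\to X_{B_j}$. So its trace image consists of the forms $f^{1/q}\mathrm{vol}_B$, where $f$ runs over the trace image of $H^0(Y_{B_j},K_Y)$.

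The second map is finite and birational, since $a$ is separable. So its trace is the identity on rational forms. Up to a nonzero scalar, $\mathrm{vol}_B$ corresponds to $s_0$ in the dualizing sheaf of $X_B$. Taking the union over $j$ proves the claim.

### Step 4: reduction to $p$-rank zero

Let $\hat C_0\subset\hat A$ be the largest abelian subvariety of $p$-rank $0$, and let $A\to C_0$ be the dual quotient. We claim:
$$\text{every element of }N\text{ is algebraic over }k(C_0).\tag{6.2}$$
The use of (PR) here follows [HP].

Let $Z$ be an irreducible component of $S$ that contains a $p$-power torsion point. The closures of $\bigcup_{j\ge i}p^jZ$ form a descending chain in $S$, by Lemma 3.2. The chain stabilizes at a closed set $Z_\infty$ with $pZ_\infty=Z_\infty$, and multiplication by $p$ permutes the components of $Z_\infty$.

Each of these components contains $p^jZ$ for some large $j$, so it contains $0$. Each has finite stabilizer, since otherwise $S\cap(-S)$ would contain a nonzero abelian subvariety. By (PR), $Z_\infty\subset\hat C_0$. So $Z$ maps to a $p$-power torsion point of $\hat A/\hat C_0$.

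Give $S$ the scheme structure defined by $\operatorname{Ann}\bar\Lambda$. Remove the components that contain no $p$-power torsion point. The remaining open subscheme is of finite type and maps to finitely many $p$-power torsion points of $\hat A/\hat C_0$. So for some $M$ it is contained in the group scheme $[p^M]^{-1}\hat C_0=\hat C_0+\hat A[p^M]$.

Hence each element of $N$ is killed by the ideal of $\hat C_0[p^j]+\hat A[p^M]$ for some $j$. It is therefore defined on the pullback of $X$ along the isogeny dual to this subgroup. Multiplication by $p^j$ on $C_0$ is purely inseparable, so
$$N\subset L\cdot k(B_M)\cdot k(C_0)^{\rm perf}.$$
The field on the right is finitely generated over $k(C_0)^{\rm perf}$. By Step 3, it contains all $p$-power roots of every element of $N$. An element transcendental over $k(C_0)^{\rm perf}$ cannot have this property. This proves (6.2).

### Step 5: an element of $N_0\cap L_{\rm et}$ with nonzero trace

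Put $\operatorname{tr}=\operatorname{Tr}_{L_\infty/F_\infty}$. This map is $\mathcal R$-linear and commutes with taking $p$-th roots. It sends $N$ into $k$, because the trace of a regular top form on $X_B$ is a regular top form on $B$. By (6.1), it is nonzero on $N_0$.

Let $R=\widehat{\mathcal O}_{\hat A,0}$, regarded as a factor of $\mathcal R$. Let $I=\operatorname{Ann}_RN_0$, and let $J\subset R$ be the annihilator of $L_{\rm et}$. Since $N_0$ has socle $k$, it is the Matlis dual of $R/I$, and its endomorphism ring is $R/I$. So some $r\in R$ acts on $N_0$ as $\operatorname{tr}$. Both $r$ and $\operatorname{tr}$ vanish on the other weight spaces, so $r$ acts as $\operatorname{tr}$ on all of $N$.

The submodule of $N_0$ killed by $J$ is $N_0\cap L_{\rm et}$. By Matlis duality its annihilator is $I+J$.

Suppose that $\operatorname{tr}$ vanishes on $N_0\cap L_{\rm et}$. Then we may choose $r\in J$. For a power $q$ of $p$, define an operator on $L_\infty$ by
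$$r_q(f)=\big(r(f^q)\big)^{1/q}.$$
It belongs to the analogue of $\mathcal R$ for the tower $B_j^{1/q}\to A^{1/q}$. The kernels in that tower are subgroup schemes of the kernels of $B_j^{1/q}\to A$, so $r_q\in\mathcal R$.

The operator $r_q$ agrees with $\operatorname{tr}$ on $N^{1/q}$. By Step 3 and the commutativity of $\mathcal R$, it agrees with $\operatorname{tr}$ on $N$. But for each $f\in N$ we have $f^q\in L_{\rm et}$ when $q$ is large, and then $r_q(f)=0$. So $\operatorname{tr}$ vanishes on $N$, a contradiction.

Hence there is $f\in N_0\cap L_{\rm et}$ with $\operatorname{tr}f\ne0$.

### Step 6: conclusion

Let $G$ be the quotient of the abelian pro-$p$ group $\operatorname{Gal}(L_{\rm et}/L)$ by the stabilizer of $f$. Let $B\to A$ be the corresponding étale isogeny. Then $f\in N_1(B)_0$.

The kernel of $B\to C_0$ is smooth. Its group of components is a $p$-group that embeds in an abelian variety isogenous to $C_0$, so it is trivial. Thus $k(B)/k(C_0)$ is a regular extension.

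Let $F$ be the algebraic closure of $k(C_0)$ in $k(X_B)$. It is finite and separable over $k(C_0)$, and linearly disjoint from $k(B)$. By (6.2), $f\in F$. Therefore
$$0\neq\operatorname{tr}f=[k(X_B):F\cdot k(B)]\cdot\operatorname{Tr}_{F/k(C_0)}f.$$
The group $G$ acts faithfully on $F$ over $k(C_0)$. By transitivity of the trace, $\sum_{t\in G}tf\ne0$.

Since $G$ is a $p$-group, $\sum_{t\in G}t$ spans the socle of $k[G]$. So $k[G]f$ is free of rank one, and $\dim N_1(B)_0\geq|G|$. By Lemma 4.1, $\operatorname{res}(N_1(B)_0)$ is all of $\mathcal O(G)\cong k^{|G|}$, and this algebra embeds in the field $k(X_B)$. A field has no nontrivial idempotents, so $G$ is trivial.

Thus $f\in H^0(X,D)=k$, and $\operatorname{tr}$ is injective on the socle of $N_0$. It is then injective on $N_0$, so $N_0=k$. By (6.1), $[L:k(A)]=1$. ∎

## 7. Proof of Theorem 1

Let $X$ be as in Theorem 1, with Albanese morphism $a:X\to A$. By Chow's lemma there is a birational morphism $X_1\to X$ from a normal projective variety. Then $X_1$ has maximal Albanese dimension and $P_2(X_1)\le P_2(X)\le1$.

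By Corollary 3.4 and Section 4, we may assume that $X_1$ satisfies $(*)$. By Propositions 5.1 and 6.1, its Albanese morphism $X_1\to A_1$ is birational.

The induced map of abelian varieties $A_1\to A$ is generically finite onto its image, hence finite. So $A_1$ is the middle term of the Stein factorization of $X_1\to A$. Since $X$ is normal, it is also the middle term of the Stein factorization of $a$. Thus $a$ factors through a birational morphism $X\to A_1$. By the universal property of $a$, the map $A_1\to A$ is an isomorphism. ∎
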